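\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Rn}{\mathbb{R}^n}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\pp}{\mathsf{p}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}

\title[Gradient regularity at the endpoint $p=1$]{Interior $C^{1,\alpha}$ regularity of mixed local-nonlocal energy minimizers at the endpoint $p=1$}
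\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Gradient regularity, mixed local-nonlocal, total variation, facets, almost minimal boundaries}
\subjclass[2020]{35B65, 35J75, 35R09, 49N60}

\begin{document}

\begin{abstract}
We prove that bounded minimizers of
$$w\mapsto |Dw|(\Omega)-\int_\Omega fw\dd x+\frac1{2q}\iint\frac{|w(x)-w(y)|^q}{|x-y|^{n+sq}}\dd x\dd y$$
are locally $C^{1,\alpha}$, including across their facets, when $f\in C^{0,\gamma}$, $0\le\gamma<1$, and $sq>q-1-\gamma$. The result holds for all $n\ge2$ and $q>1$, and the condition on the exponents is necessary. For smooth $f$ it covers the range $1<q<\frac{2}{1-s}$. Outside this range $C^{1,\alpha}$ regularity fails even for constant $f$.
\end{abstract}

\maketitle

\section{Introduction}

Minimizers of the mixed energies
$$w\mapsto\int_\Omega\Bigl(\frac1p|\nabla w|^p-fw\Bigr)\dd x+\frac1{2q}\iint\frac{|w(x)-w(y)|^q}{|x-y|^{n+sq}}\dd x\dd y,\qquad 0<s<1<q,$$
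with bounded $f$ are now known to have H\"older continuous gradients whenever $p>1$. After the linear theory in \cite{BDVV} and the results for $p=q$ in \cite{GK,GL}, this was shown by De Filippis and Mingione \cite{DFM} for $sq<p$, and by Biswas and Topp \cite{BT} for $p\le sq$. Both proofs end by comparing the minimizer with a $p$-harmonic function on a small ball. The regularity therefore comes from the local term, and no condition on $s$ and $q$ is needed.

This article treats $p=1$, where the local term is the total variation. It still dominates on small balls, but it no longer provides regularity: every monotone function of one variable minimizes it. It also creates \emph{facets}, regions where the minimizer is constant and the field $\nabla u/|\nabla u|$ is undefined. The local term diffuses only along the level sets, and all smoothing across them has to come from the nonlocal term, which is of lower order. So neither term is a perturbation of the other. We determine exactly when the two together produce a H\"older continuous gradient.

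\subsection{Setting and main results}
Let $n\ge2$, $s\in(0,1)$, $q\in(1,\infty)$, and let $\Omega\subset\Rn$ be a bounded open set. With $C_\Omega=(\Rn\times\Rn)\setminus(\Omega^c\times\Omega^c)$, put
\begin{equation}\label{energy}
\mathcal E(w,\Omega)=|Dw|(\Omega)-\int_\Omega fw\dd x+\frac1{2q}\iint_{C_\Omega}\frac{|w(x)-w(y)|^q}{|x-y|^{n+sq}}\dd x\dd y .
\end{equation}
We call $u:\Rn\to\R$ a \emph{minimizer} if $u\in BV(\Omega)$, $\mathcal E(u,\Omega)<\infty$, and $\mathcal E(u,\Omega)\le\mathcal E(w,\Omega)$ whenever $\{w\ne u\}\Subset\Omega$. We use the convention $C^{0,0}=L^\infty$, and write
$$\texttt{data}=\Bigl(n,s,q,\gamma,\|f\|_{C^{0,\gamma}(\Omega)},\|u\|_{L^\infty(\Omega)},\sup_{x\in\Omega}\int_{\Rn}\frac{|u(y)|^{q-1}}{1+|x-y|^{n+sq}}\dd y\Bigr).$$

\begin{thm}\label{T-main}
Let $\gamma\in[0,1)$, $f\in C^{0,\gamma}(\Omega)$, and suppose that
\begin{equation}\label{range}
sq>q-1-\gamma .
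\end{equation}
There is $\alpha=\alpha(n,s,q,\gamma)>0$ such that every minimizer $u\in L^\infty(\Omega)$ of \eqref{energy} belongs to $C^{1,\alpha}_{\rm loc}(\Omega)$. For $\Omega_0\Subset\Omega$, the norm $\|u\|_{C^{1,\alpha}(\Omega_0)}$ is bounded in terms of $\texttt{data}$ and $\dist(\Omega_0,\partial\Omega)$.
\end{thm}

The restriction \eqref{range}, which has no counterpart for $p>1$, cannot be weakened.

\begin{thm}\label{T-sharp}
\begin{itemize}
\item[(i)] If $\gamma\in[0,1)$ and $sq\le q-1-\gamma$, there is a bounded minimizer in a ball, with $f\in C^{0,\gamma}$, which is not differentiable at any point of a hyperplane.
\item[(ii)] If $q\ge\frac2{1-s}$, there is a bounded minimizer in $B_1$, with constant $f$, which is not in $C^{1,\alpha}_{\rm loc}(B_1)$ for any $\alpha>0$.
\end{itemize}
\end{thm}

Thus for bounded sources the theorem of \cite{BT} extends to $p=1$ if and only if $q<\frac1{1-s}$. For smooth sources it extends if and only if $q<\frac2{1-s}$. In particular, the equation $-\Delta_1u+(-\Delta)^su=f$ with smooth $f$ is covered for every $s\in(0,1)$. To our knowledge, continuity of the gradient was not known for \eqref{energy} for any pair $(s,q)$, even with $f=0$.

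The closest earlier results concern two neighbouring problems. For the local equation $-\Delta_1u-\Delta_qu=f$, which models Bingham fluids and crystal surfaces, $C^1$ regularity was proved by Giga and Tsubouchi \cite{GiTs} for convex solutions and by Tsubouchi \cite{Ts} in general. The H\"older estimates in \cite{Ts} are for truncations of the gradient which vanish near the facet. Sobolev and H\"older estimates for the version in which both operators are fractional are due to Li and Zhang \cite{LZ1,LZ2}. For the fractional $q$-Laplacian alone, Lipschitz bounds were obtained in \cite{BT25,BS}, and Giovagnoli, Jesus and Silvestre \cite{GJS} proved $C^{1,\alpha}$ regularity for $2\le q<\frac2{1-s}$. See \cite{GJ,Zh} for source terms and for $q<2$. Lee, Ok and Song \cite{LOS} have recently shown that fractional $q$-harmonic functions are $C^{1,\alpha}$ for all $s$ and $q$, which should be contrasted with Theorem~\ref{T-sharp}(ii). None of these regularity theorems is used below.

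We now describe the proof. Suppose that $|\nabla u|\lesssim\mu$. The two terms of the energy balance on thin curved cylinders, of thickness $h$ across the level sets and of width
$$\rho=h^{1-q(1-s)/2}\mu^{(1-q)/2}\gg h$$
along them. On these cylinders we shrink a ball containing the values of $\nabla u$, in three steps.

First, we run an Ishii--Lions argument \cite{IL} that is localized across the level sets by a function of $u$ itself, which costs nothing in the $1$-Laplacian. Either the ball shrinks, or $u$ is almost affine on one small ball of radius comparable to $h$. Second, we propagate this information along the level sets, from distance $h$ to a distance comparable to $\rho$. This is the main new step. The level sets are almost minimal, and an inner variation shows that their averaged spacing nearly solves the Jacobi equation. A rigidity argument for this equation also keeps away the singular points that level sets may have when $n\ge8$. Third, the same Ishii--Lions argument turns closeness to an affine function into closeness of the gradients.

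Several ingredients are borrowed. The alternative between decay and closeness to an affine function, and the use of the Ishii--Lions method in the third step, follow \cite{GJS}. The Lipschitz estimate adapts \cite{BT25,BS,BT}, and the use of the nonlocal term at a contact point goes back to \cite{Sil}. Level sets were used in the regularity theory of total variation problems in \cite{CCN}, and Jacobi fields arise as limits of gaps between minimal hypersurfaces in \cite{Sim}.

\begin{rem}
(i) Local boundedness is not a restriction. If \eqref{VI} below is tested with $-\eta^q(u-k)_+$, the total variation contributes at most $\int(u-k)_+|\nabla\eta^q|$. This has the form of the tail term in the Caccioppoli inequality of \cite{DKP}, so the iteration there applies.

(ii) The exponent $\alpha$ comes from a compactness argument and is not explicit. The inner variation in Section~\ref{S-prop} differentiates the kernel, so merely measurable kernels are not covered.
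\end{rem}

Section~\ref{S-visc} contains the viscosity tools. Section~\ref{S-lip} proves the Lipschitz bound, and Section~\ref{S-level} studies the level sets. Theorem~\ref{T-main} is proved in Section~\ref{S-alpha}, and Theorem~\ref{T-sharp} in Section~\ref{S-sharp}.

A constant is \emph{universal} if it depends only on $n,s,q,\gamma$. We write $[\,\cdot\,]_\nu$ for the H\"older seminorm, with $[\,\cdot\,]_0$ the oscillation, and $B'_r$ for balls in $\R^{n-1}$.

\section{Viscosity framework and preliminary estimates}\label{S-visc}

Throughout we write
$$J(t)=|t|^{q-2}t,\qquad K(z)=|z|^{-n-sq},\qquad \tau=sq-q+1<1,\qquad \bar q=\min\{1,q-1\}.$$
Condition \eqref{range} reads $\tau+\gamma>0$. It implies $\tau+\bar q=\min\{1+\tau,sq\}>0$. So in the proof of Theorem~\ref{T-main} we may lower $\gamma$ and assume $\gamma\le\bar q$. The present section does not use \eqref{range}. Recall that
\begin{equation}\label{Jineq}
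|J(a)-J(b)|\approx(|a|+|b|)^{q-2}|a-b|\le(|a|+|b|)^{q-1-\bar q}|a-b|^{\bar q}.
\end{equation}

\begin{lem}\label{L-sphere}
Let $\pp\in\Rn$, and let $a,b$ be measurable functions.
\begin{itemize}
\item[(i)] If $|a-\pp\cdot z|,|b-\pp\cdot z|\le w\varrho$ and $|a-b|\le\lambda w\varrho$ on $\partial B_\varrho$, then
$$\int_{\partial B_\varrho}|J(a)-J(b)|K\dd\mathcal H^{n-1}\le C\lambda^{\bar q}\,w\,(|\pp|+w)^{q-2}\varrho^{-1-\tau}.$$
\item[(ii)] If $a(z)\le\pp\cdot z+\Lambda|z|^2$ in $B_r$ and $\Lambda r\le C'|\pp|$, then for $0<r'<r$
$$\int_{B_r\setminus B_{r'}}J(a)K\dd z\le C|\pp|^{q-2}\Lambda r^{1-\tau},$$
where $C$ depends also on $C'$. The symmetric statement holds for lower bounds.
\end{itemize}
\end{lem}

\begin{proof}
In (i) we may take $\varrho=1$ and $\lambda\le2$. Treating $|\pp\cdot z|\ge2w$ and $|\pp\cdot z|<2w$ separately, \eqref{Jineq} bounds the integrand by $C\lambda^{\bar q}w(|\pp\cdot z|+w)^{q-2}$. Since $q-2>-1$, the last factor has integral at most $C(|\pp|+w)^{q-2}$. For (ii), use that $J$ is increasing and odd, and apply (i) to $\pp\cdot z+\Lambda|z|^2$ and $\pp\cdot z$.
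\end{proof}

Let $\sL u(x)={\rm PV}\int J(u(x)-u(x+z))K(z)\dd z$, and in weak form
$$\langle\sL u,\varphi\rangle=\frac12\iint J(u(x)-u(y))(\varphi(x)-\varphi(y))K(x-y)\dd x\dd y .$$
Rescaling will put a weight in front of the local term. We say that $u$ \emph{solves}
\begin{equation}\label{eq}
-N^2\Delta_1u+\sL u=f\quad\text{in }\Omega
\end{equation}
if, for all open $U\Subset\Omega$ and all $\varphi\in BV(\Rn)\cap W^{s,q}(\Rn)$ with compact support in $U$,
\begin{equation}\label{VI}
N^2\bigl(|D(u+\varphi)|(U)-|Du|(U)\bigr)+\langle\sL u,\varphi\rangle\ge\int f\varphi\dd x .
\end{equation}
By convexity, a function of finite energy solves \eqref{eq} if and only if it minimizes the corresponding energy. We fix a bounded Borel representative of $f$, with upper and lower semicontinuous envelopes $f^*$ and $f_*$.

In the rest of this section $u\in C(\Rn)\cap L^\infty(\Rn)$ solves \eqref{eq}. The next statement is proved as in \cite{KKL,BT}.

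\begin{prop}\label{P-visc}
Let $\varphi\in C^2$ touch $u$ from above at $x$ in $B_r(x)\Subset\Omega$, with $\nabla\varphi(x)\ne0$. Let $\varphi_r$ equal $\varphi$ in $B_r(x)$ and $u$ elsewhere. Then $-N^2\Delta_1\varphi(x)+\sL\varphi_r(x)\le f^*(x)$. The symmetric statement holds from below.
\end{prop}

\begin{proof}
Suppose not. By Lemma~\ref{L-sphere}(ii), the principal values converge uniformly near $x$, also after small $C^2$ perturbations of $\varphi$. So there are a small ball $B\ni x$ and a bump $\chi\ge0$ supported in $B$, with $\chi(x)>0$, such that $\tilde\varphi=\varphi_r-\chi$ satisfies $\nabla\tilde\varphi\ne0$ and $-N^2\Delta_1\tilde\varphi+\sL\tilde\varphi>f$ in $B$.

The function $w=(u-\tilde\varphi)_+$ is continuous, supported in $B$, and positive at $x$. By submodularity and convexity of the total variation,
$$|D(u-w)|(B)-|Du|(B)\le|D\tilde\varphi|(B)-|D(\tilde\varphi+w)|(B)\le\int w\,\Delta_1\tilde\varphi\dd x .$$
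Monotonicity of $J$ gives $\langle\sL u,w\rangle\ge\langle\sL\tilde\varphi,w\rangle=\int w\,\sL\tilde\varphi$. Testing \eqref{VI} with $-w$ now yields $\int(N^2\Delta_1\tilde\varphi-\sL\tilde\varphi+f)w\ge0$, a contradiction.
\end{proof}

All our doubling functions have the form
\begin{equation}\label{Psi}
\Psi(x,y)=\Theta(u(x))-u(y)-\phi(x-y)-\eta(x),\qquad\phi(z)=\pp\cdot z+\phi_0(|z|),
\end{equation}
where $\Theta,\eta$ are $C^2$, $\Theta'>0$, and $\phi_0\in C^2(0,\infty)$. Let $\bar x\ne\bar y$ be points of $\Omega$. Put $\bar z=\bar x-\bar y$, $\ell=|\bar z|$, $\xi=\nabla\phi(\bar z)$, and
\begin{gather*}
a(z)=u(\bar x+z)-u(\bar x),\qquad b(z)=u(\bar y+z)-u(\bar y),\\
A(z)=\Theta(u(\bar x+z))-\Theta(u(\bar x))-\eta(\bar x+z)+\eta(\bar x).
\end{gather*}
In the next two lemmas we assume that $\xi\ne0$ and that $(\bar x,\bar y)$ maximizes $\Psi$ on $B_{\ell/4}(\bar x)\times B_{\ell/4}(\bar y)$. This means
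\begin{equation}\label{maxineq}
A(z)-b(z')\le\phi(\bar z+z-z')-\phi(\bar z)\qquad\text{for }z,z'\in B_{\ell/4}.
\end{equation}

\begin{lem}\label{L-JI}
If $|\nabla\eta(\bar x)|\le|\xi|/2$, then
$$\limsup_{r\to0}\int_{|z|>r}(J(b)-J(a))K\dd z\le f^*(\bar x)-f_*(\bar y)+CN^2\Bigl(\frac{|D^2\eta(\bar x)|}{|\xi|}+\frac{|D^2\phi(\bar z)|\,|\nabla\eta(\bar x)|^2}{|\xi|^3}\Bigr).$$
\end{lem}

\begin{proof}
Let $\Phi(x,y)=\phi(x-y)+\eta(x)$. The nonlocal Jensen--Ishii lemma \cite[Lemma~1 and Proposition~3]{BI}, after a diagonal choice of its parameters, gives the following. There are functions $\Phi_k\to\Phi$ in $C^2$ on a fixed neighbourhood of $(\bar x,\bar y)$, and maximum points $(x_k,y_k)\to(\bar x,\bar y)$ of $\Theta(u(x))-u(y)-\Phi_k$ there. At these points, $(\nabla_x\Phi_k,X_k)$ is a superjet of $\Theta(u)$ and $(-\nabla_y\Phi_k,Y_k)$ is a subjet of $u$, for matrices satisfying
$${\rm diag}(X_k,-Y_k)\le D^2\Phi_k(x_k,y_k).$$

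Write $\Delta_1\varphi=F(\nabla\varphi,D^2\varphi)$, where
$$F(\xi,X)=\tr(S(\xi)XS(\xi)),\qquad S(\xi)=|\xi|^{-1/2}\bigl(I-|\xi|^{-2}\xi\otimes\xi\bigr).$$
The value of $F$ is unchanged when the function is composed with $\Theta^{-1}$. Apply Proposition~\ref{P-visc} in $B_{r'}(x_k)$ with a test function built from the superjet. On $r'<|z|<r$, use Lemma~\ref{L-sphere}(ii) with the $C^2$ upper bound for $u$ that $\Phi_k$ provides. Letting $r'\to0$ we obtain, for small $r$,
$$-N^2F(\nabla_x\Phi_k,X_k)-\int_{|z|>r}J(u(x_k+z)-u(x_k))K\dd z\le f^*(x_k)+C''r^{1-\tau},$$
with $C''$ independent of $k$ and $r$. The reverse inequality holds at $y_k$.

Put $S_1=S(\xi+\nabla\eta(\bar x))$ and $S_2=S(\xi)$. The matrix inequality gives
$$\limsup_k\bigl(F(\nabla_x\Phi_k,X_k)-F(-\nabla_y\Phi_k,Y_k)\bigr)\le\tr\bigl((S_1-S_2)D^2\phi\,(S_1-S_2)\bigr)+\tr(S_1D^2\eta\,S_1).$$
Also $|S_1-S_2|\le C|\nabla\eta(\bar x)||\xi|^{-3/2}$. Subtract the two viscosity inequalities, let $k\to\infty$, and then let $r\to0$.
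\end{proof}

The gain from the concavity of $\phi_0$ is given by the next lemma. It will be essential that the gain is linear in $\Lambda$.

\begin{lem}\label{L-gain}
We have $A\le b$ in $B_{\ell/4}$. If $|D^2\phi|\le C'|\xi|/\ell$ in $B_{\ell/2}(\bar z)$ and $\phi_0''\le-\Lambda<0$ on $[\ell/2,3\ell/2]$, then
$$\int_{c\ell<|z|<2c\ell}(J(b)-J(A))K\dd z\ge c'\Lambda|\xi|^{q-2}\ell^{1-\tau},$$
where $c\in(0,\frac18)$ and $c'>0$ depend only on $n,s,q,C'$.
\end{lem}

\begin{proof}
Taking $z'=z$ in \eqref{maxineq} gives $D:=b-A\ge0$. Let $z^*$ be the reflection of $z$ in $\bar z^\perp$, and let $z_1=z\cdot\bar z/\ell$. Adding \eqref{maxineq} for the pairs $(z,z^*)$ and $(z^*,z)$ gives
\begin{equation}\label{reflect}
D(z)+D(z^*)\ge2\phi_0(\ell)-\phi_0(\ell+2z_1)-\phi_0(\ell-2z_1)\ge4\Lambda z_1^2 .
\end{equation}
Let $\Gamma$ be the cone on which $|z_1|\ge c_n|z|$ and $|\xi\cdot z|,|\xi\cdot z^*|\ge c_n|\xi||z|$. It is invariant under the reflection, and it fills half of each sphere if $c_n$ is small.

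Taking $z'=0$ or $z=0$ in \eqref{maxineq}, we find for $z\in\Gamma\cap B_{2c\ell}$ and small $c$ that
$$A(z)\le\xi\cdot z+\tfrac14|\xi\cdot z|,\qquad b(z)\ge\xi\cdot z-\tfrac14|\xi\cdot z| .$$
Hence $[A(z),b(z)]$ contains an interval of length $\min\{D(z),\frac14|\xi\cdot z|\}$ on which $J'\approx(|\xi||z|)^{q-2}$. Since $\Lambda\le C'|\xi|/\ell$, we also have $2\Lambda z_1^2\le\frac14|\xi\cdot z|$. By \eqref{reflect}, the bound $J(b)-J(A)\gtrsim\Lambda|\xi|^{q-2}|z|^q$ therefore holds at $z$ or at $z^*$. Integration gives the result.
\end{proof}

\section{Local Lipschitz regularity}\label{S-lip}

From here until Section~\ref{S-sharp} we assume \eqref{range}. In this section $N=1$.

\begin{thm}\label{T-lip}
Under the assumptions of Theorem~\ref{T-main}, $u$ is locally Lipschitz in $\Omega$. Its Lipschitz norm in $\Omega_0\Subset\Omega$ is bounded in terms of $\texttt{data}$ and $\dist(\Omega_0,\partial\Omega)$.
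\end{thm}

We use the usual localization. Let $\chi\in C_c^\infty(\Omega)$ equal $1$ near a closed ball $\bar B$. Then $\chi u$ solves \eqref{eq} in $B$ with the source
\begin{equation}\label{cutoff}
\tilde f(x)=f(x)+\int_{\{\chi\ne1\}}\bigl[J(u(x)-\chi(y)u(y))-J(u(x)-u(y))\bigr]K(x-y)\dd y .
\end{equation}
This source is bounded. By \eqref{Jineq}, it belongs to $C^{0,\min\{\gamma,\nu\bar q\}}(B)$ if $u\in C^{0,\nu}(B)$.

\begin{lem}\label{L-boot}
For every sufficiently small $\theta$ with $1/\theta\in2\mathbb N$, depending on $s,q,\gamma$, the following holds. Let $\nu\in[0,1)$, and let $u\in C(\Rn)\cap L^\infty(\Rn)$ satisfy $[u]_\nu<\infty$ and solve \eqref{eq} in $B_{2r}$ with $f\in C^{0,\min\{\gamma,\nu\bar q\}}$. Then $u\in C^{0,\nu'}(B_r)$ for $\nu'=\min\{1,\nu+\theta\}$, with a bound depending only on the exponents, $n$, $r$ and these norms.
\end{lem}

\begin{proof}
Fix $x_0\in B_r$. In \eqref{Psi} take $\Theta={\rm id}$, $\pp=0$, and
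$$\phi_0(t)=L\bigl(t^{\nu'}-\tfrac14t^{\nu'+\theta}\bigr),\qquad\eta(x)=M|x-x_0|^{1/\theta},$$
where $M(r/2)^{1/\theta}=[u]_0+1$. It suffices to show that $\Psi\le0$ on $\{|x-y|\le1\}$ for large $L$.

Otherwise there is a positive maximum at some $(\bar x,\bar y)$. At this point $|\bar x-x_0|<r/2$, $\eta(\bar x)\le C\ell^\nu$ and $\ell>0$, and $\ell\to0$ as $L\to\infty$. For large $L$ we have $|\xi|\approx L\ell^{\nu'-1}$, and $\phi_0''\le-cL\ell^{\nu'+\theta-2}$ on $[\ell/2,3\ell/2]$. Put $E=\nu(q-1)-sq$. Lemma~\ref{L-gain} gives a gain of at least $cG$, where
$$G=L^{q-1}\ell^{\nu'(q-1)-sq+\theta}=L^{q-1}\ell^{E+O(\theta)} .$$

Let $r_0=c_1\ell^{1+\theta/(1-\tau)}$. By \eqref{maxineq} and Lemma~\ref{L-sphere}(ii), the region $|z|<r_0$ contributes at least $-Cc_1^{1-\tau}G$ to the integral in Lemma~\ref{L-JI}. We fix $c_1$ so small that this is absorbed by half of the gain.

If $|z|\le\ell^{\nu\theta}$, then $|a-A|\le C\ell^{\nu(1-\theta)}|z|$. For all $z$ we have $A\le b$ and $a-b\le C\ell^\nu$. Hence $a-b\le C\ell^{\nu-\theta}\min\{|z|,1\}$ everywhere. We apply \eqref{Jineq} to $|J(a)-J(A)|$ on $r_0<|z|<\ell/4$, and to $(J(a)-J(b))_+$ on $|z|>\ell/4$. The total loss is at most
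$$C\ell^{(\nu-\theta)\bar q}\int_{|z|>r_0}\min\{|z|,1\}^{\nu(q-1-\bar q)+\bar q}K\dd z\le C\ell^{-O(\theta)}\bigl(\ell^{\nu\bar q}+\ell^{E+\bar q}\bigr).$$
Finally, $|\nabla\eta(\bar x)|+|D^2\eta(\bar x)|\le C\ell^{\nu-2\theta}$. So the right side in Lemma~\ref{L-JI} is at most $C\ell^{\min\{\gamma,\nu\bar q\}}+C\ell^{1-O(\theta)}$.

Each of the exponents $\gamma$, $\nu\bar q$, $E+\bar q$ and $1$ exceeds $E$ by at least $\min\{\gamma+\tau,\bar q\}>0$, uniformly in $\nu$. For small $\theta$ and large $L$ the gain thus dominates all other terms, which contradicts Lemma~\ref{L-JI}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T-lip}]
Once $u$ is known to be continuous, finitely many applications of \eqref{cutoff} and Lemma~\ref{L-boot} give the result. To prove continuity we may assume, by \eqref{cutoff}, that $u\in BV(\Rn)\cap W^{s,q}(\Rn)$ is bounded, has compact support, and solves \eqref{eq} near a closed ball $\bar B$. Extend $f$ by zero, and put
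$$\mathcal F(w)=|Dw|(\Rn)+\frac1{2q}[w]^q_{W^{s,q}(\Rn)}-\int fw\dd x .$$
Let $s'=\frac12$ and $q'=2n+2$. Let $u_j$ be mollifications of $u$, and choose $\eps_j\downarrow0$ with $\eps_j[u_j]_{W^{s',q'}}^{q'}\to0$. Let $w_j$ minimize $\mathcal F+\eps_j[\,\cdot\,]^{q'}_{W^{s',q'}}$ among functions equal to $u_j$ outside $B$. It is continuous because $s'q'>n$.

The $w_j$ are uniformly bounded. Indeed, for $k>\|u\|_\infty$, truncation at height $k$ increases none of the seminorms. The pairs $x\in B$, $y\notin B$ show that it lowers the $W^{s,q}$ term by at least $c(k-\|u\|_\infty)^{q-1}\int(w_j-k)_+$. The source term grows by at most $\|f\|_\infty\int(w_j-k)_+$. So $w_j\le k$ for a large fixed $k$, and the lower bound is symmetric.

The equation for $w_j$ contains a second nonlocal operator, with exponents $(s',q')$ and a positive weight. Proposition~\ref{P-visc} and Lemma~\ref{L-JI} hold for the sum, with the same proofs. For $\nu=0$, the proof of Lemma~\ref{L-boot} shows that the gain exceeds the nonlocal losses for any pair of exponents, once $\theta$ is small and $L$ is large. The new term is therefore nonnegative and can be dropped. Hence the $w_j$ are uniformly locally H\"older continuous in $B$.

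A subsequence converges in $L^1$ to a function $w$ that is continuous in $B$, equals $u$ outside $B$, and satisfies $\mathcal F(w)\le\mathcal F(u)$. By strict convexity, $w=u$.
\end{proof}

\section{Regularity of the level sets}\label{S-level}

Fix universal numbers
\begin{equation}\label{tau1}
\max\{\tau,0\}<\tau_1<\frac{1+\tau}2,\qquad\beta=\frac{1-\tau_1}2,\qquad\beta'=\frac{1-\tau_1}{1+\tau_1}.
\end{equation}
We call $u$ \emph{normalized} if it solves \eqref{eq} in $B_3$ with $N=1$ and $[f]_\gamma\le1$, is $1$-Lipschitz in $\Rn$, is constant outside a compact set, and satisfies
\begin{equation}\label{curv}
|\langle\sL u-f,\varphi\rangle|\le\tfrac14\bigl(\varsigma^{1-\tau_1}\|\nabla\varphi\|_{L^1}+\varsigma^{-\tau_1}\|\varphi\|_{L^1}\bigr)\qquad\text{for }\varphi\in C_c^\infty(B_3),\ 0<\varsigma\le1 .
\end{equation}

It suffices to prove a universal $C^{1,\alpha}$ estimate in $B_1$ for normalized solutions. Indeed, by Theorem~\ref{T-lip} and \eqref{cutoff} we may take $u$ Lipschitz with compact support. Splitting the kernel at $|z|=\varsigma$ then gives \eqref{curv} with some constant in place of $\frac14$. The function $\lambda^{-\frac{sq-1}{q-1}}u(x_0+\lambda x)$ solves \eqref{eq} with the source $\lambda f(x_0+\lambda x)$. This rescaling multiplies the Lipschitz constant by $\lambda^{q(1-s)/(q-1)}$ and the constant in \eqref{curv} by $\lambda^{1-\tau_1}$. So the rescaled function is normalized for small $\lambda$.

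From now on $u$ is normalized, constants are universal unless stated otherwise, and $E_t=\{u>t\}$.

\begin{lem}\label{L-almost}
Let $B\subset B_2$ be a ball of radius $\varrho\le1$. For all $t\in\R$, $\varsigma\in(0,1]$ and all sets $F$ with $F\triangle E_t\Subset B$,
$$P(E_t,B)\le P(F,B)+C\varsigma^{1-\tau_1}\varrho^{n-1}+\varsigma^{-\tau_1}|E_t\triangle F| .$$
\end{lem}

\begin{proof}
By \eqref{VI} and the Hahn--Banach theorem, there is a field $Z$ with $|Z|\le1$, $Z\cdot\nabla u=|\nabla u|$ and $\dv Z=\sL u-f$. Let $w=\min\{1,k(u-t)_+\}$. Then $Z\cdot\nabla w=|\nabla w|$, so \eqref{curv} gives
$$\int_B|\nabla w|\le|D(w+\varphi)|(B)+\tfrac14\varsigma^{1-\tau_1}|D\varphi|(B)+\tfrac14\varsigma^{-\tau_1}\|\varphi\|_{L^1}$$
for $\varphi\in C_c^\infty(B)$. By mollification this holds for all $\varphi\in BV$ with compact support in $B$.

Take $\varphi=(1_F-w)1_{\tilde B}$, where $\tilde B\Subset B$ is a concentric ball. With $F$ replaced by the empty set we get $\int_{\tilde B}|\nabla w|\le C\varrho^{n-1}$, and so $P(E_t,B)\le C\varrho^{n-1}$. For the given $F$ we may assume $P(F,B)\le P(E_t,B)$, so that $|D\varphi|(B)\le C\varrho^{n-1}$. Let $k\to\infty$. The jump of $w+\varphi$ on $\partial\tilde B$ tends to zero for almost every $\tilde B\Supset F\triangle E_t$. Lower semicontinuity gives the claim.
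\end{proof}

With $\varsigma=\varrho$ we get $P(E_t,B)\le P(F,B)+C\varrho^{n-1+2\beta}$. So every $E_t$ is almost minimal in the sense of Tamanini \cite{Tam1,Tam2}. Besides the density estimates, we use the following known facts, in any orthonormal coordinates centred in $B_{3/2}$. Here $\sC_r=B'_{4r}\times(-4r,4r)$.
\begin{itemize}
\item[(T1)] Dilations by factors tending to infinity of such sets subconverge in $L^1_{\rm loc}(\Rn)$ to perimeter minimizers.
\item[(T2)] There is a universal $\eps_*>0$ with the following property. If $r\le\eps_*$ and $|(E_t\triangle\{x_n>0\})\cap B_{8r}|\le\eps_*r^n$, then $E_t\cap\sC_r=\{x_n>\psi_t(x')\}\cap\sC_r$, where $\|r^{-1}\psi_t(r\,\cdot)\|_{C^{1,\beta}(B'_4)}\le1$.
\item[(T3)] A perimeter minimizer in $\Rn$ that agrees with $\{x_n>0\}$ near the origin is this half-space. This holds because the regular part of its boundary is analytic, dense, and connected \cite[Theorem~1]{BG}.
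\end{itemize}
The equality in (T2) is exact, not only up to null sets. Since $E_t$ is open, it lies in the open epigraph. If a point of the open epigraph had $u\le t$, the density estimates for $E_{t'}$ would fail near it as $t'\downarrow t$.

Let $\cM(\xi)=\xi/\sqrt{1+|\xi|^2}$.

\begin{lem}\label{L-graph}
Suppose the conclusion of {\rm(T2)} holds for the levels $t<t'$, with $r\le\eps_*$, and let $d=\psi_{t'}-\psi_t\ge0$. Then
$$|\nabla d|\le C\bigl(d/r+d^\beta\bigr)\ \text{ in }B'_{2r},\qquad[\nabla\psi_t]_{\beta;B'_r}\le C\bigl(r^{-\beta}\|\nabla\psi_t\|_{L^\infty(B'_{4r})}+1\bigr).$$
\end{lem}

\begin{proof}
Let $\varphi$ be supported in a ball of radius $\varrho\le r$ inside $B'_{4r}$, with $|\nabla\varphi|\le1$. Apply Lemma~\ref{L-almost} to the epigraphs of $\psi_t\pm\varrho^{\beta'}\varphi$, with $\varsigma=\varrho^{1+\beta'}$. Since $\varsigma^{1-\tau_1}=\varrho^{2\beta'}$, the distribution $\mathcal T=\dv\cM(\nabla\psi_t)$ satisfies
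$$|\langle\mathcal T,\varphi\rangle|\le C\varrho^{n-1+\beta'}.$$
Let $\mathsf j_\varrho$ be a standard mollifier in $\R^{n-1}$. Since $\partial_\varrho\mathsf j_\varrho=-\dv(\varrho^{-1}x'\mathsf j_\varrho)$, in $B'_{3r}$ we have
$$\mathcal T=\mathcal T*\mathsf j_r+\dv G,\qquad G=\int_0^r\mathcal T*(\varrho^{-1}x'\mathsf j_\varrho)\dd\varrho .$$
The integrand is $O(\varrho^{\beta'-1})$, and its gradient is $O(\varrho^{\beta'-2})$. Hence $[G]_{\beta'}\le C$, and also $|\mathcal T*\mathsf j_r|\le Cr^{\beta'-1}$.

Both $\psi_t$ and $d$ thus solve linear, uniformly elliptic equations in divergence form with such right sides. The coefficients have $C^{0,\beta}$ seminorm at most $Cr^{-\beta}$, and $\beta<\beta'$. The second claim is the Schauder estimate \cite[Theorem~8.32]{GT}. Combining that estimate with the Harnack inequality \cite[Theorems~8.17, 8.18]{GT} on $B'_\varrho(x')$ gives
$$|\nabla d(x')|\le C\bigl(d(x')/\varrho+\varrho^{\beta'}\bigr)\qquad\text{for }0<\varrho\le r .$$
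Optimizing in $\varrho$ gives the first claim, because $\beta'/(1+\beta')=\beta$.
\end{proof}

\section{Local $C^{1,\alpha}$ regularity}\label{S-alpha}

\subsection{Intrinsic cylinders}
Fix a point of $B_1$. We translate it to the origin and subtract a constant, so that $u(0)=0$. Define
$$Q(H,\mu)=\bigl\{x:\ |x|<H^{\frac{1+\tau}2}\mu^{\frac{1-q}2},\ |u(x)|<\mu H\bigr\}.$$
Let $\lambda_0\le\frac18$ be a small dimensional multiple of $\eps_*$, and let $\alpha_0>0$ be a small universal number, fixed below. Let $H\in(0,1)$, $e\in\Rn$, $\omega>0$ and $\mu=|e|+\omega$. We call $(H,e,\omega)$ \emph{admissible} if
\begin{itemize}
\item[(A1)] $H^{\alpha_0}\le\omega\le1$, and either $e=0$ or $\omega\le\lambda_0|e|$;
\item[(A2)] $|\nabla u-e|\le\omega$ a.e.\ in $Q(H,\mu)$;
\item[(A3)] $|\nabla u(x+z)-e|\le6\lambda_0^{-1}\omega(1+|z|/H)^{\alpha_0}$ for all $x\in Q(H,\mu)$ and a.e.\ $z\in\Rn$.
\end{itemize}
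Note that then $\mu\le3$. Theorem~\ref{T-main} will follow by iterating the next result.

\begin{prop}\label{P-key}
There are universal $\delta,\vartheta_0,H_0\in(0,\frac12)$ such that, for every admissible triple with $H\le H_0$, one of the following holds:
\begin{itemize}
\item[(i)] $|\nabla u-e|\le(1-\delta)\omega$ a.e.\ in $Q(\vartheta_0H,\mu)$;
\item[(ii)] $|\nabla u-e'|\le\lambda_0\omega$ a.e.\ in $Q(\vartheta_0H,\mu)$, for some $e'$ with $|e'-e|=\omega$.
\end{itemize}
\end{prop}

To prove it we rescale. For a large parameter $R$, put
$$h=HR^{-\frac2{1+\tau}},\qquad v(x)=\frac{u(hx)}{\mu h},\qquad N^2=h^{\tau-1}\mu^{1-q},\qquad g(x)=h^\tau\mu^{1-q}f(hx).$$
Then $-N^2\Delta_1v+\sL v=g$ in $B_{1/h}$. \emph{Until the proposition is proved, we write $e,\omega$ for $e/\mu,\omega/\mu$.} Thus $|e|+\omega=1$, and either $e=0$ or $\omega\le\lambda_0|e|$. On $\cQ=\{|x|<RN,\ |v|<R\}$ we have
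\begin{equation}\label{S}
|\nabla v-e|\le\omega\ \text{ in }\cQ,\qquad|\nabla v(x+z)-e|\le C\omega(1+|z|)^{\alpha_0}\ \text{ for }x\in\cQ .
\end{equation}

The lower order errors will be measured by
$$\fs=hRN+\omega^{-1}\bigl(N^{-\bar q}+[g]_\gamma+Nh^{2\beta}+(hN)^\beta\bigr).$$
By (A1),
$$\omega\ge h^{\alpha_0}/3,\qquad ch^{-\frac{1-\tau}2}\le N\le h^{-\frac{1-\tau}2-q\alpha_0},\qquad[g]_\gamma\le h^{\tau+\gamma-q\alpha_0}.$$
We have $|\tau|<1$, $\tau+\gamma>0$ and $2\beta>\frac{1-\tau}2$. So we can fix $\alpha_0$ such that $\fs\le CRh^c$ for a universal $c>0$. In particular, for fixed $R$, the quantity $\fs$ is as small as we like when $H$ is small.

We also require $q\alpha_0\le\sigma:=\frac12(\bar q+\tau)$. Apply Lemma~\ref{L-sphere}(i) with $\pp=e$, $w=C\omega\varrho^{\alpha_0}$ and $\lambda=C|x-y|/\varrho$. For $x\in\cQ$, $|x-y|\le1$ and $\Upsilon\ge\frac12$, it gives
\begin{equation}\label{tail}
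\int_{|z|>\Upsilon}\bigl|J(v(x+z)-v(x))-J(v(y+z)-v(y))\bigr|K\dd z\le C\omega|x-y|^{\bar q}\,\Upsilon^{-\sigma}.
\end{equation}

\subsection{The Ishii--Lions argument on a cylinder}
Let $\theta>0$ be small and universal, with $1/\theta\in2\mathbb N$. Let $\chi=\chi_0^{1/\theta}$, where $\chi_0:\R\to[0,1]$ is smooth and even, vanishes on $[-\frac12,\frac12]$, and equals $1$ outside $(-1,1)$. Then $|\chi'|\le C\chi^{1-\theta}$ and $|\chi''|\le C\chi^{1-2\theta}$. Let $\zeta$ be smooth on $(0,\infty)$, with
$$\zeta(t)=t+t^{1+\theta}\ \text{ on }[0,\tfrac12],\qquad0\le\zeta(t)\le2t,\qquad\zeta=0\ \text{ on }[1,\infty).$$
Fix $\kappa_0\in(0,\frac14)$ such that $\kappa_0|\zeta'|\le\lambda_0/4$ and $\kappa_0|\chi'|\le\frac14$. For $\kappa\in(0,\kappa_0]$ and $\eps\in(0,1]$, put $\Upsilon=\kappa^{-1/\sigma}$ and
\begin{gather*}
\cU=\{(x,y):\ |x|\le2\eps N,\ |v(x)|\le\Upsilon+1,\ |x-y|\le2\},\qquad\cQ_\eps=\{|x|<\eps N/2,\ |v|<\tfrac12\},\\
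\phi(z)=\pp\cdot z+\omega\bigl(\lambda|z|-\kappa\zeta(|z|)\bigr).
\end{gather*}
Here either $\pp=e$ and $\lambda=1$, or $|\pp-e|=\omega$ and $\lambda=\lambda_0$. In both cases $\frac12\le|\nabla\phi|\le2$ and $|D^2\phi(z)|\le C\omega/|z|$. Finally, let $p_0=\frac4{1+\tau}$.

\begin{lem}\label{L-master}
Let $R$ be large and $\fs$ small, depending on $\kappa$ and $\eps$. Suppose that on $\cU$
\begin{equation}\label{hyp}
v(x)-v(y)-\phi(x-y)\le2\kappa\omega\min\{1,|x-y|/\kappa_0\}\,1_{\{|x-y|<1\}} .
\end{equation}
Then either $|\nabla v-\pp|\le(\lambda-\kappa)\omega$ a.e.\ in $\cQ_\eps$, or there are $\bar x,\bar y$ with $|\bar x|<\eps N$, $|v(\bar x)|<1$ and $v(\bar x)-v(\bar y)>\phi(\bar x-\bar y)$, such that
\begin{equation}\label{concl}
c_*\eps^{p_0}\le\ell=|\bar x-\bar y|<1,\qquad\int_{\ell/4<|z|<\Upsilon}|J(b)-J(a)|K\dd z\le C(\eps)\,\kappa\omega .
\end{equation}
Here $a,b$ are the increments of $v$ at $\bar x,\bar y$. The constant $c_*>0$ is universal, and $C(\eps)$ does not depend on $\kappa$.
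\end{lem}

\begin{proof}
Consider \eqref{Psi} for $v$, with
$$\Theta(t)=t-2\kappa\omega\chi(t),\qquad\eta(x)=2\kappa\omega\chi(\iota|x|),\qquad\iota=\frac1{\eps N}.$$
If $\Psi\le0$ on $\cU$, the first alternative follows by letting $y\to x$. Otherwise, let $(\bar x,\bar y)$ be a point of positive maximum. By \eqref{hyp}, $0<\ell<1$ and
\begin{equation}\label{chismall}
\chi(v(\bar x))+\chi(\iota|\bar x|)<\min\{1,\ell/\kappa_0\}.
\end{equation}
So $|\bar x|<\eps N$ and $|v(\bar x)|<1$. As $|\nabla v|\le1$ in $\cQ$, we get \eqref{maxineq}, and also $(\bar x+z,\bar y+z)\in\cU$ for $|z|\le\Upsilon$. By \eqref{chismall},
$$|\nabla\eta|\le C\kappa\omega\iota\,\ell^{1-\theta}\ \text{ in }B_\ell(\bar x),\qquad|D^2\eta(\bar x)|\le C\kappa\omega\iota^2\ell^{1-2\theta}.$$
The right side in Lemma~\ref{L-JI} is therefore at most $\kappa\omega(\ell^\gamma+C\eps^{-2}\ell^{1-2\theta})$.

We bound the left side from below on four regions. Since $\fs$ is small, any quantity $C(\kappa)\iota^{\bar q}$ is at most $\kappa\omega$. Let $m=\Theta'(v(\bar x))\in[\frac12,\frac32]$. Then $|m-1|\le C\kappa\omega\ell^{1-\theta}$, and
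\begin{equation}\label{taylor}
\Theta(v(\bar x+z))-\Theta(v(\bar x))=m\,a(z)\bigl(1+O(\kappa\omega|z|)\bigr)\qquad\text{for }|z|\le1 .
\end{equation}

\emph{Region $|z|<r_0$}, where $r_0^{1-\tau}=c_1\kappa\ell^{1-\tau+\theta}$ and $c_1$ is small and universal. By \eqref{maxineq} and \eqref{taylor}, $a$ is bounded above, and $b$ below, by linear functions of slope $\approx1$ up to the error $C\omega|z|^2/\ell$. By Lemma~\ref{L-sphere}(ii), this region contributes at least $-Cc_1\kappa\omega\ell^{\theta-\tau}$.

\emph{Region $r_0<|z|<\ell/4$.} Put $m_1=m^{1-q}$, so that $J(a)=m_1J(ma)$. By \eqref{taylor} and \eqref{Jineq},
$$|J(ma)-J(A)|\le C\kappa\omega|z|^q+C(\iota\ell^{1-\theta})^{\bar q}|z|^{q-1}.$$
Its integral against $K$ over this region is at most $C\kappa\omega\ell^{\bar q-\tau-O(\theta)}$. Next,
$$J(b)-m_1J(A)=\min\{1,m_1\}(J(b)-J(A))+(1-m_1)_+J(b)-(m_1-1)_+J(A).$$
By Lemma~\ref{L-sphere}(ii), the last two terms contribute at least $-C\kappa\omega\ell^{1-\theta-\tau}$. The first term is nonnegative. If $\ell\le\frac14$, it contributes at least $c\kappa\omega\ell^{\theta-\tau}$, by Lemma~\ref{L-gain} with $\Lambda=c\kappa\omega\ell^{\theta-1}$.

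\emph{Region $\ell/4<|z|<\Upsilon$.} Write $J(b)-J(a)=|J(b)-J(a)|-2(J(a)-J(b))_+$. Maximality gives $a-b\le a-A$. By \eqref{hyp} and $\Psi(\bar x,\bar y)>0$, we also have $a-b\le C\kappa\omega\ell$. If $\chi(t)\le C\ell$, then treating $|t'|\le\ell^\theta$ and $|t'|>\ell^\theta$ separately we find
$$\min\{\ell,\chi(t+t')-\chi(t)\}\le C\ell^{1-\theta}\min\{|t'|,1\}.$$
Thus $a-b\le C\kappa\omega\ell^{1-\theta}\bigl(\min\{|a|,1\}+\iota|z|\bigr)$. We apply \eqref{Jineq} to these two increments in turn, using $|a|\le|z|$, and get
$$(J(a)-J(b))_+\le C\kappa\omega\ell^{1-\theta}|z|^{q-1-\bar q}\min\{|z|,1\}^{\bar q}+C(\iota\ell^{1-\theta})^{\bar q}|z|^{q-1}.$$
Since $\bar q+\tau>0$, its integral over this region is at most $C\kappa\omega\ell^{-O(\theta)}(\ell^{\bar q}+\ell^{\bar q-\tau})$.

\emph{Region $|z|>\Upsilon$.} By \eqref{tail}, it contributes at least $-C\kappa\omega\ell^{\bar q}$.

The exponents $\gamma$, $\bar q$ and $\bar q-\tau$ all exceed $-\tau$. So for small $\theta$, Lemma~\ref{L-JI} gives
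$$c\,1_{\{\ell\le1/4\}}\ell^{\theta-\tau}+\frac1{\kappa\omega}\int_{\ell/4<|z|<\Upsilon}|J(b)-J(a)|K\dd z\le Cc_1\ell^{\theta-\tau}+C\ell^{2\theta-\tau}+C\eps^{-2}\ell^{1-2\theta}.$$
Choose $c_1$ with $Cc_1\le c/2$, and take $3\theta\le\frac{1+\tau}2$. Both claims in \eqref{concl} follow.
\end{proof}

\begin{lem}\label{L-alt}
For each $\eps\in(0,1]$ there is $\kappa\in(0,\kappa_0]$ such that the following holds when $R$ is large and $\fs$ is small, depending on $\eps$. Either $|\nabla v-e|\le(1-\kappa)\omega$ a.e.\ in $\cQ_\eps$, or there are $\bar x$ and $e'$ with
\begin{equation}\label{close}
|\bar x|\le\eps N,\quad|v(\bar x)|\le1,\quad|e'-e|=\omega,\quad\sup_{|z|\le1/\eps}|v(\bar x+z)-v(\bar x)-e'\cdot z|\le\eps\omega .
\end{equation}
\end{lem}

\begin{proof}
With $\pp=e$ and $\lambda=1$, hypothesis \eqref{hyp} follows from \eqref{S}. Suppose the lemma fails for some $\eps$. Then there is a sequence of solutions, with $\kappa\to0$, for which \eqref{concl} holds and \eqref{close} fails.

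Along a subsequence, $e$ and $\omega$ converge, and $\bar z\to z_0\ne0$. Moreover, the functions $w(z)=(b(z)-e\cdot z)/\omega$ converge locally uniformly to a $1$-Lipschitz function $w_\infty$ on $\Rn$. From $v(\bar x)-v(\bar y)>\phi(\bar z)$ we get $w_\infty(z_0)=|z_0|$.

We have $(b-a)/\omega=w(z)+w(\bar z)-w(z+\bar z)$. By \eqref{concl} and \eqref{Jineq},
$$(|a|+|b|)^{q-2}\,|b-a|/\omega\to0\quad\text{in }L^1_{\rm loc}(\{|z|>|z_0|/4\}).$$
At almost every $z$ where $(b-a)/\omega$ has a nonzero limit, $|a|+|b|$ has a positive limit. This is clear if $\omega\not\to0$. If $\omega\to0$, it holds because $|e|\to1$ and $b-e\cdot z\to0$. Hence $w_\infty(z+z_0)=w_\infty(z)+|z_0|$ for $|z|>|z_0|/4$.

The segments $[z,z+z_0]$ with such $z$ cover $\Rn$, and $w_\infty$ is $1$-Lipschitz. So $\nabla w_\infty=z_0/|z_0|$ a.e. Then \eqref{close} eventually holds with $e'=e+\omega z_0/|z_0|$, a contradiction.
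\end{proof}

\subsection{Propagation along the level sets}\label{S-prop}
In \eqref{close}, $v$ is almost affine on a ball of fixed size, whereas $N$ is arbitrarily large. We now extend this information to distances comparable to $N$.

\begin{lem}\label{L-prop}
Consider a sequence of rescaled solutions with $R,N\ge j$ and $\fs\le1/j$, the $j$-th of which satisfies \eqref{close} with $1/j$ in place of $\eps$. Along a subsequence, the following holds. For all $\delta',\Upsilon'>0$ there is $\eps\in(0,1]$ such that, for large $j$,
$$|v(x)-v(y)-e'\cdot(x-y)|\le\delta'\omega\bigl(|x-y|+\eps^{p_0}\bigr)$$
whenever $|x|\le2\eps N$, $|v(x)|\le\Upsilon'$ and $|x-y|\le2$.
\end{lem}

\begin{proof}
We omit the index $j$ and pass to subsequences freely. Move the origin to $\bar x$, subtract $v(\bar x)$, and rotate so that $e'=|e'|e_n$. Then $\frac12\le|e'|\le1$, and \eqref{S} holds with $\cQ$ replaced by $\{|x|<RN/2,\ |v|<R/2\}$.

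Now let $E_t=\{v>t\}$ and $T=j^{1/4}$. The results of Section~\ref{S-level} apply at all radii $r\le RN$, because $hRN\to0$. In the present variables Lemma~\ref{L-graph} reads
\begin{equation}\label{graphs}
|\nabla d|\le C\bigl(d/r+(hd)^\beta\bigr),\qquad[\nabla\psi_t]_{\beta;B'_r}\le C\bigl(r^{-\beta}\|\nabla\psi_t\|_\infty+h^\beta\bigr).
\end{equation}

\smallskip
\emph{Step 1: the level sets are graphs at some scale $r$.} Put
$$\mathsf e(r)=\sup_{|t|\le T}r^{-n}\bigl|(E_t\triangle\{x_n>0\})\cap B_{8r}\bigr| .$$
This function is continuous in $r$, and $\mathsf e(T^2)\to0$ by \eqref{close}. Whenever (T2) applies at a radius $r\ge T^2$, \eqref{close} also gives
\begin{equation}\label{centre}
\psi_t=t/|e'|+o(\omega)\quad\text{in }B'_1,\ \text{ uniformly for }|t|\le T .
\end{equation}

If $e=0$, then $\omega=1$ and $e'=e_n$. In this case let $r$ be the largest number not exceeding $N/16$ such that $\mathsf e\le\eps_*$ on $[T^2,r]$.

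If $e\ne0$, then $|\nabla v-e'|\le2\omega$ in the cylinder. So in $B_{RN/2}$ the sets $E_t$, $|t|\le T$, are monotone in every unit direction whose last component exceeds $4\omega$. Hence $\mathsf e(RN/16)\le C(n)\lambda_0+o(1)\le\eps_*$, by the choice of $\lambda_0$, and the graphs given by (T2) have slope at most $C\omega$. By \eqref{graphs}, the oscillation of $\nabla\psi_t$ on $B'_N$ is at most $C(\omega R^{-\beta}+(hN)^\beta)=o(\omega)$. With \eqref{centre} this gives
\begin{equation}\label{flat}
\nabla\psi_t=o(\omega)\quad\text{in }B'_N\qquad(\text{if }e\ne0).
\end{equation}
In this case put $r=N/16$.

In both cases the sets $E_t$, $|t|\le T$, are epigraphs in $\sC_r$, with the bounds of (T2). Almost everywhere in $\sC_r\cap\{|v|<T\}$ we have $\partial_nv\ge0$ and $\nabla v=\partial_nv\,(-\nabla\psi_{v(x)}(x'),1)$. The limits of $r^{-1}\psi_{\pm T}(r\,\cdot)$ are ordered minimal graphs through the origin, so they coincide. Hence $r^{-1}\psi_t(r\,\cdot)$ converges in $C^1(B'_4)$, uniformly in $t$, to a single minimal graph $\psi$.

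Let $\mathsf s=\pm1$ be the sign of $(e'-e)\cdot e_n$, with $\mathsf s=1$ if this vanishes. We claim that
\begin{equation}\label{sign}
\mathsf s\,(|e'|-\partial_nv)\ge-o(\omega)\quad\text{a.e.\ in }\sC_r\cap\{|v|<T\}.
\end{equation}
For $e=0$ this holds with zero on the right. For $e\ne0$, the bound $|\nabla v-e|\le|e'-e|$ is equivalent to
$$|\nabla v-e'|^2\le2(e'-e)\cdot(e'-\nabla v).$$
Where the left side of \eqref{sign} is negative, \eqref{flat} bounds the right side here by $o(\omega^2)$. This proves \eqref{sign}.

\smallskip
\emph{Step 2: an equation for the averaged spacing.} Let $\sB(t)=\cos^2(\pi t/2)$ on $[-1,1]$, and $\sB=0$ elsewhere. Then $\int\sB=1$ and $\sum_{i\in\mathbb Z}\sB(t-i)=1$. Fix $i\in\mathbb Z$, and for large $j$ define, with integrals in $x_n$ taken inside $\sC_r$,
\begin{align*}
d_i(x')&=\int\sB(v-i)\dd x_n=\int_0^1|\sB'(t)|\,(\psi_{i+t}-\psi_{i-t})(x')\dd t,\\
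D_i(x'/r)&=\frac{\mathsf s}\omega\bigl(|e'|\,d_i(x')-1\bigr)=\frac{\mathsf s}\omega\int\sB(v-i)\,(|e'|-\partial_nv)\dd x_n .
\end{align*}
By \eqref{sign} and \eqref{centre}, $D_i\ge-o(1)$ and $D_i(0)\to0$. Also $1+d_i\le C(2+D_i)$. The thickness $\mathsf w=\sup(\psi_{i+1}-\psi_{i-1})$ satisfies $\mathsf w=o(r\omega)$. For $e=0$ this follows from Step~1. For $e\ne0$ it holds because $\mathsf w\le C$ and $N\omega\to\infty$.

For $\varphi\in C_c^1(B'_{2r})$, let $X=\varphi(x')\sB'(v-i)e_n$ in $\sC_r$, and $X=0$ elsewhere. This Lipschitz field is supported in
$$\Sigma=\{x\in\sC_r:\ x'\in\supp\varphi,\ |v(x)-i|\le1\}.$$
We compare $v$ with $v\circ({\rm id}+\upsilon X)^{-1}$ for small $|\upsilon|$. This replaces the graph $\psi_{i+t}$ by $\psi_{i+t}+\upsilon\sB'(t)\varphi$. Split $K=K_1+K_2$, where $K_2=\chi(|z|)K$, and let $\sL_2$ be the operator with kernel $K_2$. We differentiate the energy at $\upsilon=0$, using the coarea formula for the total variation and a change of variables for the $K_1$ part. This gives
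\begin{equation}\label{inner}
N^2\int\sB'(t)\int\cM(\nabla\psi_{i+t})\cdot\nabla\varphi\dd x'\dd t=I_2-I_1,
\end{equation}
where
\begin{gather*}
I_2=\int\varphi(x')\int\sB'(t)\,(\sL_2v-g)(x',\psi_{i+t}(x'))\dd t\dd x',\qquad I_1=\frac1{2q}\iint|v(x+z)-v(x)|^q\,Y\dd x\dd z,\\
Y=\nabla K_1(z)\cdot(X(x+z)-X(x))+K_1(z)\bigl(\dv X(x+z)+\dv X(x)\bigr).
\end{gather*}

For each $z\ne0$ we have $\int Y\dd x=0$, and
$$\int|Y|\dd x\le CK(z)1_{B_1}(z)\int|\nabla X|\dd x\le CK(z)1_{B_1}(z)\int(|\varphi|+\mathsf w|\nabla\varphi|)\dd x' .$$
So in $I_1$ we may subtract $|e\cdot z|^q$ from $|v(x+z)-v(x)|^q$, and the difference is $O(\omega|z|^q)$. In $I_2$ we pair the levels $i\pm t$, since $\sB'$ is odd. By \eqref{tail} and $[g]_\gamma=o(\omega)$, the function $\sL_2v-g$ changes by at most $C\omega$ over a vertical step of length at most one in $\Sigma$. Therefore
\begin{equation}\label{crude}
|I_1|+|I_2|\le C\omega\int\bigl((1+d_i)|\varphi|+\mathsf w|\nabla\varphi|\bigr)\dd x' .
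\end{equation}

We will also need a refinement. Let $m>0$ and $L\ge1$, and let $\pp$ satisfy $|\pp|\approx1$ and $|\pp-e|\le C\omega$. Suppose that
\begin{equation}\label{refhyp}
|v(x)-v(y)-\pp\cdot(x-y)|\le m\omega\quad\text{when }\dist(x,\Sigma)\le L+1,\ |x-y|\le1 .
\end{equation}
Then \eqref{crude} holds with $C\omega$ replaced by $C\omega(m^{1-\tau_1}+L^{-\sigma}+o(1))$. We may assume $m\le1$. In $I_1$ we subtract $|\pp\cdot z|^q$, and use $\min\{|z|,m\}\le m^{1-\tau_1}|z|^{\tau_1}$ together with $\tau_1>\tau$. In $I_2$ we use \eqref{tail} for $|z|>L$. For $\frac12<|z|<L$ we use Lemma~\ref{L-sphere}(i) with $w=Cm\omega$ and $\lambda=C/|z|$.

Next we linearize the left side of \eqref{inner}. With $\sA_i=D\cM(\nabla\psi_i)$, Taylor's formula and \eqref{graphs} give, in $B'_{2r}$,
$$\Bigl|\int\sB'(t)\cM(\nabla\psi_{i+t})\dd t+\sA_i\nabla d_i\Bigr|\le C\int|\sB'(t)|\,|\nabla\psi_{i+t}-\nabla\psi_i|^2\dd t\le C\Bigl(\frac{\mathsf w}{r^2}+h^{2\beta}\Bigr)(1+d_i).$$
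The factor in front of $1+d_i$ is $o(\omega/r)$. Combining this with \eqref{inner} and \eqref{crude}, and passing to the variable $x'/r$, we obtain
\begin{equation}\label{jacobi}
\Bigl|\int\sA_i\nabla D_i\cdot\nabla\varphi\Bigr|\le\int(2+D_i)\Bigl(C\frac{r^2}{N^2}|\varphi|+o(1)|\nabla\varphi|\Bigr)\qquad\text{for }\varphi\in C_c^1(B'_2).
\end{equation}

By duality, the positive function $U=2+D_i$ solves an equation $\dv(\sA_i\nabla U+\mathbf bU)+\mathbf cU=0$ with $|\mathbf b|+|\mathbf c|\le C$. Since $U(0)\to2$, the Harnack, H\"older and Caccioppoli inequalities \cite[Chapter~8]{GT} bound $D_i$ in $C^{0,c}(B'_1)\cap H^1(B'_1)$. The bound is universal for large $j$. By a diagonal argument, $D_i\to D_i^\infty$ uniformly in $B'_1$ for every $i$. With $\sA=D\cM(\nabla\psi)$ and $\varkappa=\lim r/N$, the limits satisfy
\begin{equation}\label{limit}
0\le D_i^\infty\le C,\qquad D_i^\infty(0)=0,\qquad|\dv(\sA\nabla D_i^\infty)|\le C\varkappa^2\quad\text{in }B'_1 .
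\end{equation}

\smallskip
\emph{Step 3: $\nabla\psi(0)=0$ and $\varkappa>0$.} For $e\ne0$ we have $\psi=0$ and $\varkappa=\frac1{16}$. So let $e=0$. Since $|\nabla v|\le1$,
$$d_0\ge\int\sB(v)|\nabla v|\dd x_n=\int\sB(t)\sqrt{1+|\nabla\psi_t|^2}\dd t .$$
In the limit, $1+D_0^\infty\ge W:=\sqrt{1+|\nabla\psi|^2}$. At the origin this forces $\nabla\psi(0)=0$, and equality holds there.

Suppose that $\varkappa=0$. Then $1+D_0^\infty$ solves the Jacobi equation $\dv(\sA\nabla\,\cdot)=0$. The derivatives of $\psi$ solve it too, so
$$\dv(\sA\nabla W)=\tr\bigl(\sA\,D^2\psi\,\sA\,D^2\psi\bigr)\ge0 .$$
By the strong maximum principle, $W=1+D_0^\infty$. Thus $D^2\psi=0$, and $\psi=0$ in $B'_1$.

On the other hand, $r<N/16$ for large $j$, so $\mathsf e(r)=\eps_*$. Choose levels $t_j$ at which the quantity in the definition of $\mathsf e(r)$ exceeds $\eps_*/2$. By (T1), the sets $r^{-1}E_{t_j}$ converge to a perimeter minimizer in $\Rn$. It agrees with $\{x_n>0\}$ near the origin, but not in $B_8$. This contradicts (T3).

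\smallskip
\emph{Step 4: the order of vanishing.} For $\varrho\le1$ put $\mathsf m(\varrho)=\sup_i\sup_{B'_\varrho}D_i^\infty$. Let $\pp=|e'|(-\pp',1)$ with $|\pp'|\le1$. Let $x\in\sC_r$ be such that $v(x)$ lies in a fixed bounded set and $x'/r$ lies in a fixed compact subset of $B'_\varrho$. We claim that, for $|x-y|\le2$,
\begin{equation}\label{path}
|v(x)-v(y)-\pp\cdot(x-y)|\le|x-y|\sup_{|t|\le T}\sup_{B'_2(x')}|\nabla\psi_t-\pp'|+C\omega\bigl(\mathsf m(\varrho)+o(1)\bigr).
\end{equation}
To see this, go from $x$ to $y$ first orthogonally to $\pp$, and then vertically. The first segment gives the first term. The second segment meets the support of $\sB(v-i)$ for a bounded number of indices $i$. By \eqref{sign}, the integral of $|\partial_nv-|e'||$ over it is at most the sum of $\omega(D_i+o(1))$ over these indices. This proves \eqref{path} for almost every pair $x,y$, and then for all pairs by continuity.

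Now fix $y_0\in B'_\varrho$, $m>C\mathsf m(\varrho)$ and $L\ge1$. Take $\pp'=\nabla\psi(y_0)$, and let $\varphi(r\,\cdot)$ be supported in a sufficiently small ball about $y_0$. By \eqref{path}, condition \eqref{refhyp} holds for large $j$; when $e\ne0$ we use \eqref{flat} here. We use the refined form of \eqref{crude} in \eqref{jacobi}, and let $j\to\infty$ and then $L\to\infty$. Since $y_0$ and $m$ were arbitrary,
$$|\dv(\sA\nabla D_i^\infty)|\le C\,\mathsf m(\varrho)^{1-\tau_1}\quad\text{in }B'_\varrho,\ \text{ for all }i .$$
By \eqref{limit} and the Harnack inequality, $\mathsf m(\varrho/4)\le C\varrho^2\mathsf m(\varrho)^{1-\tau_1}$. Iterating from $\mathsf m\le C$, we find that $\mathsf m(\varrho)=O(\varrho^k)$ for every $k<2/\tau_1$. By \eqref{tau1}, we can fix such a $k$ with $k>p_0$.

Finally, the points $x$ in the statement satisfy $|x|\le3\eps N\le(4\eps/\varkappa)\,r$ in the new coordinates. Apply \eqref{path} with $\pp'=0$ and $\varrho=5\eps/\varkappa$. The supremum in \eqref{path} is at most $\omega(C\varrho^\beta+o(1))$, by Step~3 and \eqref{flat}. Hence
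$$|v(x)-v(y)-e'\cdot(x-y)|\le C(\varkappa)\,\omega\bigl(\eps^\beta|x-y|+\eps^k+o(1)\bigr).$$
The lemma follows by taking $\eps$ small and then $j$ large.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Proposition~\ref{P-key}]
For each $j$, let $\kappa_j$ and $R_j\ge j$ be given by Lemma~\ref{L-alt} for $\eps=1/j$. Choose $\vartheta_j$ so small that the rescaled image of $Q(\vartheta_jH,\mu)$ lies in $\cQ_{1/j}$. Choose $H_j$ so small that, for $H\le H_j$ and $R=R_j$, Lemma~\ref{L-alt} applies, $N\ge j$ and $\fs\le1/j$.

Suppose the proposition fails with the constants $(\kappa_j,\vartheta_j,H_j)$ for every $j$. Since (i) fails, the $j$-th counterexample satisfies \eqref{close} with $\eps=1/j$. Apply Lemma~\ref{L-prop} with $\Upsilon'=\kappa_0^{-1/\sigma}+1$ and
$$\delta'<\min\{\kappa_0,\ \lambda_0/4,\ c_*\lambda_0/2\},$$
and let $\eps$ be the number it provides.

Consider Lemma~\ref{L-master} with this $\eps$, and with $\kappa=\kappa_0$, $\pp=e'$, $\lambda=\lambda_0$. For large $j$ we have, on $\cU$,
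$$v(x)-v(y)-\phi(x-y)\le\omega\min\bigl\{2|x-y|,\ \delta'\eps^{p_0}-\tfrac12\lambda_0|x-y|\bigr\}.$$
This implies \eqref{hyp}. It also shows that the left side can be positive only if $|x-y|<c_*\eps^{p_0}$. So the second alternative of Lemma~\ref{L-master} is impossible. Hence $|\nabla v-e'|\le\lambda_0\omega$ in $\cQ_\eps\supset\cQ_{1/j}$. This is (ii), a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T-main}]
We return to the normalized solution $u$ and to the original meaning of $e$ and $\omega$. Let $\frac12Q(H,\mu)$ be the set obtained by halving both bounds in the definition of $Q(H,\mu)$. Decrease $H_0$ so that $H\le H^{\frac{1+\tau}2}3^{\frac{1-q}2}$ for $H\le H_0$. Then (A2) implies
\begin{equation}\label{balls}
B_{H/2}(x)\subset Q(H,\mu)\qquad\text{for }x\in\tfrac12Q(H,\mu).
\end{equation}
Choose a universal $\vartheta$ such that $\vartheta^{\alpha_0}\le\lambda_0$ and
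$$Q(\vartheta H,\mu')\subset Q(\vartheta_0H,\mu)\cap\tfrac12Q(H,\mu)\qquad\text{whenever }\mu/4\le\mu'\le2\mu .$$

We construct admissible triples $(H_k,e^k,\omega_k)$ with $H_k=\vartheta^kH_0$, starting from $e^0=0$ and $\omega_0=1$. Given the $k$-th triple, apply Proposition~\ref{P-key}. In case (i) put $(e^{k+1},\omega_{k+1})=(e^k,(1-\delta)\omega_k)$. In case (ii) put $(e^{k+1},\omega_{k+1})=(e',\lambda_0\omega_k)$. In both cases $\mu_{k+1}/\mu_k\in[\frac14,2]$, so (A2) is preserved. Condition (A1) is preserved because $\omega_{k+1}\ge\vartheta^{\alpha_0}\omega_k$, and because $|e'|\ge\omega_k$ in case (ii).

To check (A3) at step $k\ge1$, let $x\in Q(H_k,\mu_k)$. Let $i\le k-1$ be the largest index with $|z|<H_i/2$, and let $i=0$ if there is none. By \eqref{balls}, or by the global Lipschitz bound if $i=0$,
$$|\nabla u(x+z)-e^k|\le3\omega_i\le3\lambda_0^{-1}\omega_k(H_{i+1}/H_k)^{\alpha_0}.$$
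Since $H_{i+1}\le\max\{H_k,2|z|\}$, this gives (A3).

Thus $|\nabla u-e^k|\le(1-\delta)^k$ a.e.\ in $B_{H_k/2}$, for every $k$. The centre was an arbitrary point of $B_1$. So $\nabla u$ is H\"older continuous in $B_1$ with exponent $\alpha=\log(1-\delta)/\log\vartheta$ and a universal seminorm. Undoing the normalization of Section~\ref{S-level} completes the proof.
\end{proof}

\section{Sharpness of the range}\label{S-sharp}

Both examples depend only on $x_1$. We write $\bar K(t)=\int_{\R^{n-1}}K(t,z')\dd z'=c\,|t|^{-1-sq}$.

\begin{proof}[Proof of Theorem~\ref{T-sharp}{\rm(i)}]
Here $\tau\le-\gamma$. Let $w(t)=t(2+\sin\log|t|)$ on $[-1,1]$, extended by constants. This function is odd and is not differentiable at $0$. On $(-1,1)\setminus\{0\}$ it satisfies $\frac12\le w'\le4$ and $|w''|\le2/|t|$. Put $u(x)=w(x_1)$. Since $u$ is monotone in $x_1$, compactly supported perturbations cannot lower its total variation. So $u$ is a minimizer in $B_{1/2}$ with $f=\sL u$, once we show that $f\in C^{0,\gamma}(B_{1/2})$.

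If $\tau<0$, the integral defining $f$ converges absolutely and $f$ is bounded. Note that $\gamma<\bar q$. For $\ell=|x-y|\le1$, \eqref{Jineq} gives
$$|f(x)-f(y)|\le C\int\min\{|z|,\ell\}^{\bar q}\min\{|z|,1\}^{q-1-\bar q}K\dd z\le C\ell^\gamma .$$

If $\tau=0$, then $\gamma=0$. For $|x_1|,t\le\frac12$ we have
$$|w(x_1+t)+w(x_1-t)-2w(x_1)|\le C\min\{t^2/|x_1|,\ |x_1|\},$$
where the second bound uses that $w$ is odd. Both increments $w(x_1+t)-w(x_1)$ and $w(x_1)-w(x_1-t)$ are comparable to $t$. Pairing $z$ with $-z$, we see that the truncated integrals defining $\sL u(x)$ are bounded by
$$C+C\int_0^\infty\min\{t^2/|x_1|,|x_1|\}\,t^{-2}\dd t\le C .$$
Hence $f\in L^\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T-sharp}{\rm(ii)}]
Here $sq\le q-2$, and so $q>2$. Let $w$ be the unique minimizer of
$$|Dw|(\R)+\frac1{2q}\iint_{\R^2}|w(t)-w(t')|^q\bar K(t-t')\dd t\dd t'-\Lambda\int_\R w\dd t$$
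among functions vanishing outside $(-1,1)$. Choose $\Lambda$ so large that $w\not\equiv0$. Then $w\ge0$, and $w$ is bounded by the truncation argument in the proof of Theorem~\ref{T-lip}. By symmetric rearrangement \cite{AL} and uniqueness, $w$ is even and nonincreasing in $|t|$. Integrating the one-dimensional inequality \eqref{VI} over lines parallel to $e_1$ shows that $u(x)=w(x_1)$ is a minimizer in $B_1$ with $f=\Lambda$.

Let $\mathcal H=\sL w-\Lambda$, where $\sL$ now has the kernel $\bar K$. The function $w$ is not constant on $(-1,1)$. Otherwise $sq<1$, and $\mathcal H\to+\infty$ at $\pm1$. Then the test function $-w1_{\{1-\eps<|t|<1\}}$, which does not change the total variation, would violate \eqref{VI} for small $\eps$.

Suppose that $w\in C^{1,\alpha}_{\rm loc}(-1,1)$. Then $\mathcal H$ is continuous on $(-1,1)$. As in Lemma~\ref{L-almost}, $\mathcal H=Z'$, where $Z={\rm sign}\,w'$ on $\{w'\ne0\}$. So $\mathcal H=0$ on $\{w'\ne0\}$. Since $Z$ is continuous and $w$ is even, the number $t_0=\inf\{t>0:w'(t)\ne0\}$ lies in $(0,1)$. We have $w'(t_0)=0$, and $\mathcal H$ vanishes along a sequence decreasing to $t_0$.

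The function $\mathcal H$ is differentiable at $t_0$. To see this, split the kernel with a smooth cutoff. Near the origin, the difference quotients of $J(w(t)-w(t+z))$ in $t$ are bounded by $C|z|^{q-2+\alpha}$. This is integrable against $\bar K$, because $sq\le q-2$. In the remaining part we take $t+z$ as the variable of integration, and differentiate the smooth kernel and $J$. It follows that $\mathcal H'(t_0)=0$.

On the other hand, let $V=(w(t_0)-w)^{q-1}$. It is even, nondecreasing in $|t|$, zero on $[-t_0,t_0]$, and not constant. Since $w'(t_0)=0$, the same differentiation gives
$$\mathcal H'(t_0)=\int_\R\bar K(t-t_0)\dd V(t)=\int_{(t_0,\infty)}\bigl(\bar K(t-t_0)-\bar K(t+t_0)\bigr)\dd V(t)>0 .$$
This contradiction completes the proof.
\end{proof}

\end{document}
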